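\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}\ }

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp uniform-in-time propagation of chaos\\ via PDEs in Wasserstein space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when $k$ particles in a system of $N$ mean-field diffusions stay, uniformly in time, within relative entropy $O(k^2/N^2)$ of independent copies of their McKean--Vlasov limit. For smooth confining drifts, this holds if and only if the limit equation is exponentially stable. The interaction need not be weak. In particular, we answer two questions of Arnese and Lacker on displacement monotone drifts and on flat convex mean-field Langevin dynamics. The proof combines a PDE on Wasserstein space with nonlinear filtering.
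\end{abstract}

\section{Introduction}

We study the system of $N$ interacting diffusions in $\R^d$
\begin{equation}\label{particles}
\di X_t^i=b(X_t^i,m_t^N)\,\di t+\sqrt2\,\di W_t^i,\qquad m_t^N=\frac1N\sum_{j=1}^N\delta_{X_t^j},\qquad i=1,\dots,N.
\end{equation}
The Brownian motions $W^i$ are independent, and independent of the initial positions, which are i.i.d.\ with law $\mu_0$. The drift $b$ is defined on $\R^d\times\Pc_2(\R^d)$, where $\Pc_2(\R^d)$ is the space of probability measures with a finite second moment. As $N\to\infty$, each particle approaches the solution of
\begin{equation}\label{MKV}
\di X_t=b(X_t,\mu_t)\,\di t+\sqrt2\,\di W_t,\qquad \mu_t=\mathrm{Law}(X_t)=:S_t\mu_0 .
\end{equation}
Let $\pi_t^{k,N}$ be the law of $(X_t^1,\dots,X_t^k)$ and let $H$ denote relative entropy. We ask when
\begin{equation}\label{sharp}
\sup_{t\ge0}H\big(\pi_t^{k,N}\,\big|\,\mu_t^{\otimes k}\big)\le C\,\frac{k^2}{N^2},\qquad 1\le k\le N .
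\end{equation}

The rate $k^2/N^2$ is due to Lacker \cite{Lac23}. He proved it on bounded time intervals for pairwise interactions, through a hierarchy of entropy inequalities, and showed on a Gaussian example that it cannot be improved. Lacker and Le Flem \cite{LL23} obtained \eqref{sharp} when the interaction is weak relative to the noise; see also \cite{MRW24}, and \cite{BD24} for correlation estimates under weak interaction. Ren and Wang \cite{RW24} removed the smallness condition for a class of stationary Gibbs measures. Arnese and Lacker \cite{AL26} treated non-pairwise drifts, and proved \eqref{sharp} for displacement monotone drifts with a small interaction. They leave open whether smallness can be removed, even in the pairwise case.

A main application is the mean-field Langevin dynamics, in which
\begin{equation}\label{MFLD}
b(x,\mu)=-\partial_\mu\Psi(\mu)(x)
\end{equation}
for an energy $\Psi$. In the training of two-layer neural networks, $\Psi$ is \emph{flat convex}, that is, convex along linear interpolations of measures. The limit equation then converges exponentially fast \cite{Chi22,NWS22}, and uniform-in-time entropy estimates with a term of order $k/N$ are available \cite{CRW22}. The sharp rate in this regime is a second problem left open in \cite{AL26}.

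We solve both problems as special cases of a characterization. For smooth confining drifts, \eqref{sharp} holds for all initial laws with finite moments \emph{if and only if} the flow $S_t$ converges exponentially fast to an equilibrium (Theorems \ref{th:suff} and \ref{th:nec}). In that case the entropy of the trajectories on any time window of length $T$ is $O((1+T)k^2/N^2)$.

Our starting point is the method of Germain, Pham and Warin \cite{GPW22}. They evaluate a smooth solution of a PDE on $\Pc_2(\R^d)$ along the empirical measure, obtain an It\^o decomposition with a defect of order $1/N$, and conclude by linearization and a change of measure. Related expansions appear in \cite{MM13,CDLL19,CST22}, and Delarue and Tse \cite{DT25} made them uniform in time on the torus. Used directly, such a decomposition gives a bias of order $1/N$ and fluctuations of order $N^{-1/2}$, and the latter only yield the entropy rate $k/N$. Our additional step is to project the decomposition on the filtration of $k$ particles. Only $k$ noises remain, and each has a coefficient of order $1/N$. This replaces the entropy hierarchy, which is where the earlier smallness conditions arise.

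Section \ref{sec:main} introduces the PDE and the filtering representation, and states the results. Section \ref{sec:proof} contains the proofs.

\section{Particle marginals and Wasserstein PDEs}\label{sec:main}

We write $\la\mu,\varphi\ra=\int\varphi\,\di\mu$ and $\|\mu\|_2=\la\mu,|x|^2\ra^{1/2}$, and we denote the Wasserstein distances by $\Wc_1$ and $\Wc_2$. The Lions derivative and the linear derivative are related by $\partial_\mu\Phi(\mu)(y)=D_y\frac{\delta\Phi}{\delta m}(\mu,y)$; see \cite[Chapter 5]{CD18}. As in \cite{AL26}, a function of $(x,\mu)$, or of $\mu$ alone, is of class $\Cc^r$ if all its derivatives of total order $1,\dots,r$ exist and are bounded and Lipschitz. Derivatives are taken in $x$, in $\mu$, and in the variables created by $\partial_\mu$. The function itself may be unbounded.

Let $b$ and $\Phi:\Pc_2(\R^d)\to\R$ be of class $\Cc^2$, and set $v(\tau,\mu)=\Phi(S_\tau\mu)$. By \cite[Theorem 7.2]{BLPR17} (see also \cite[Section 2]{CST22}), $v$ is $C^1$ in $\tau$ and $\Cc^2$ in $\mu$. Its derivatives in $\mu$ are jointly continuous and bounded on bounded time intervals, and
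\begin{equation}\label{PDE}
\partial_\tau v=\int_{\R^d}\big[b(y,\mu)\cdot\partial_\mu v(\tau,\mu)(y)+\mathrm{tr}\,\partial_y\partial_\mu v(\tau,\mu)(y)\big]\mu(\di y),\qquad v(0,\cdot)=\Phi .
\end{equation}
Fix $t\ge0$ and put $Y_s=v(t-s,m_s^N)$ for $s\le t$. Then $Y_t=\Phi(m_t^N)$, while $v(t,\mu_0)=\Phi(\mu_t)$. As in \cite{GPW22}, It\^o's formula in $(\R^d)^N$ and \eqref{PDE} give
\begin{equation}\label{ito}
Y_s=Y_0+\int_0^sR_r\,\di r+\sqrt2\sum_{i=1}^N\int_0^sZ_r^i\cdot\di W_r^i,
\end{equation}
where
\[
Z_r^i=\frac1N\partial_\mu v(t-r,m_r^N)(X_r^i),\qquad
R_r=\frac1{N^2}\sum_{i=1}^N\mathrm{tr}\,\partial_\mu^2v(t-r,m_r^N)(X_r^i,X_r^i).
\]

\subsection{Filtering representation}

Assume that $\mu_0$ has moments of all orders, so that the processes below do as well. Fix $k\le N$, let $(\Gc_s)$ be the augmented filtration of $X^{[k]}=(X^1,\dots,X^k)$, and write $\widehat\xi_s=\E[\xi_s|\Gc_s]$. For $i\le k$, set
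\[
\beta_s^i=b(X_s^i,m_s^N),\qquad u_s^i=\widehat\beta_s^i-b(X_s^i,\mu_s),\qquad u=(u^1,\dots,u^k).
\]
By the innovation theorem,
\[
\di X_s^i=\big(b(X_s^i,\mu_s)+u_s^i\big)\di s+\sqrt2\,\di I_s^i,\qquad i\le k,
\]
where $(I^1,\dots,I^k)$ is a $(\Gc_s)$-Brownian motion. Let $\mathbf Q^{x}_{[s,t]}$ be the path law of the same system with $u=0$, started from $x\in(\R^d)^k$ at time $s$. Girsanov's theorem gives, as in \cite{Lac23},
\begin{equation}\label{girsanov}
H\Big(\mathrm{Law}\big(X^{[k]}_{[s,t]}\,\big|\,\Gc_s\big)\,\Big|\,\mathbf Q^{X_s^{[k]}}_{[s,t]}\Big)\le\frac14\,\E\Big[\int_s^t|u_r|^2\di r\,\Big|\,\Gc_s\Big].
\end{equation}
To estimate $u$ we use the filtering equation of Fujisaki, Kallianpur and Kunita \cite{FKK72}; see also \cite[Theorem 8.1]{LS01}. For a semimartingale of the form \eqref{ito}, observed through $X^{[k]}$, it reads
\begin{equation}\label{FKK}
\widehat Y_t=\widehat Y_0+\int_0^t\widehat R_s\,\di s+\sum_{i=1}^k\int_0^t\Big(\sqrt2\,\widehat Z_s^i+\frac1{\sqrt2}\,\mathrm{Cov}\big(Y_s,\beta_s^i\,\big|\,\Gc_s\big)\Big)\cdot\di I_s^i .
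\end{equation}

\subsection{Main results}

For an interval $J$, let $\pi_J^{k,N}$ and $\mu_J$ be the laws of the paths on $J$ of $X^{[k]}$ and of the solution to \eqref{MKV}. We measure the error by
\[
\mathcal E_N^k(t,T):=H\big(\pi^{k,N}_{[t,t+T]}\,\big|\,\mu_{[t,t+T]}^{\otimes k}\big),\qquad t,T\ge0 .
\]
The case $T=0$ is the entropy in \eqref{sharp}.

\begin{Assumption}[Smooth confining drift]\label{ass:b}
The drift $b$ is of class $\Cc^3$. There are $\kappa,K>0$ such that, for all $x,y\in\R^d$ and $\mu\in\Pc_2(\R^d)$,
\begin{align}
(b(x,\mu)-b(y,\mu))\cdot(x-y)&\le-\kappa|x-y|^2+K,\label{diss1}\\
\la\mu,x\cdot b(x,\mu)\ra&\le-\kappa\|\mu\|_2^2+K.\label{diss2}
\end{align}
\end{Assumption}

\begin{Assumption}[Exponential stability of the limit equation]\label{ass:S}
There are $\mu_*\in\Pc_2(\R^d)$ and $C_0,\lambda>0$ such that
\[
\Wc_1(S_t\mu,\mu_*)\le C_0\,e^{-\lambda t}\,\Wc_2(\mu,\mu_*),\qquad t\ge0,\ \mu\in\Pc_2(\R^d).
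\]
\end{Assumption}

\begin{Remark}\rm
Assumption \ref{ass:b} holds when $b(x,\mu)+ax$ is bounded and of class $\Cc^3$ for some $a>0$, however large this perturbation is. Assumption \ref{ass:S} involves only the limit equation, and it forces $\mu_*$ to be stationary. Any other constant noise intensity reduces to \eqref{particles} by a change of time.
\end{Remark}

\begin{Theorem}\label{th:suff}
Let Assumptions \ref{ass:b} and \ref{ass:S} hold, and let $\mu_0$ have moments of all orders. There is a constant $C$ such that, for all $1\le k\le N$ and $t,T\ge0$,
\[
\mathcal E_N^k(t,T)\le C\,(1+T)\,\frac{k^2}{N^2}.
\]
In particular, \eqref{sharp} holds.
\end{Theorem}

\begin{Theorem}\label{th:nec}
Let Assumption \ref{ass:b} hold. Suppose that for every $\mu_0$ with moments of all orders there is a constant $C$ such that \eqref{sharp} holds for all $N$ and for $k\in\{1,N\}$. Then Assumption \ref{ass:S} holds.
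\end{Theorem}

\begin{Corollary}\label{cor}
Let $\mu_0$ have moments of all orders. The conclusion of Theorem \ref{th:suff} holds in each of the following cases.
\begin{itemize}
\item[(i)] The drift is of class $\Cc^3$ and displacement monotone: for some $\lambda>0$ and all square-integrable $\xi,\xi'$,
\[
\E\big[\big(b(\xi,\mathrm{Law}(\xi))-b(\xi',\mathrm{Law}(\xi'))\big)\cdot(\xi-\xi')\big]\le-\lambda\,\E|\xi-\xi'|^2 .
\]
\item[(ii)] The drift satisfies Assumption \ref{ass:b} and has the form \eqref{MFLD} with $\Psi$ flat convex.
\end{itemize}
\end{Corollary}

\begin{Remark}\rm
Case (i) includes $b(\cdot,\mu)=-\nabla U-\nabla V*\mu$ with $U$ strongly convex, $V$ convex and even, and $b\in\Cc^3$. Case (ii) includes the regularized risk of a two-layer network,
\[
\Psi(\mu)=\int\ell\big(\la\mu,h(\cdot,z)\ra,z\big)P(\di z)+\frac a2\|\mu\|_2^2,\qquad a>0 .
\]
Here $h(\cdot,z)$ is bounded with bounded derivatives, and $\ell(\cdot,z)$ is convex with locally bounded derivatives, all uniformly in $z$.

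Taking $\mu_0=\mu_*$ and letting $t\to\infty$ in \eqref{sharp} also shows that the $k$-marginal of the invariant law of \eqref{particles} is within entropy $Ck^2/N^2$ of $\mu_*^{\otimes k}$. This requires no gradient structure.
\end{Remark}

\begin{Remark}[Comparison with \cite{AL26} and \cite{DT25}]\rm
In \cite{AL26}, \eqref{sharp} is proved in case (i) under three further conditions: $b\in\Cc^6$, a $T_1$ transport inequality for $\mu_0$, and $\sup|\partial_\mu b|_{\rm op}^2<\lambda^2/3$. Corollary \ref{cor}(i) weakens the first two and removes the third. That paper also uses \eqref{PDE}, but to bound a remainder in the hierarchy.

Steps 1 and 2 of Section \ref{sec:suff} are a whole-space counterpart of the stability analysis of \cite{DT25}, which concerns the weak error $\E[\Phi(m_t^N)]-\Phi(\mu_t)$. For gradient systems, the link between uniform propagation of chaos and the absence of phase transitions is studied in \cite{DGPS23}. Our results do not cover singular kernels or non-Lipschitz drifts, and our constants are not explicit.
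\end{Remark}

\section{Proof of main results}\label{sec:proof}

Unless indicated by a subscript, constants $C$ depend only on $d$, $b$, the moments of $\mu_0$ and the integrability exponent $p\ge2$ in use. We write $M(\mu)=1+\|\mu\|_2$. For a test function $\varphi$, taken modulo constants, $[\varphi]_1$ is its Lipschitz constant and $[\varphi]_2=[\varphi]_1+\|D^2\varphi\|_\infty$.

Since $b\in\Cc^3$, the maps $b$, $D_xb$ and $\partial_\mu b$ are Lipschitz in $\mu$ for $\Wc_1$. Synchronous coupling therefore gives $\Wc_j(S_t\mu,S_t\nu)\le e^{Ct}\Wc_j(\mu,\nu)$ for $j=1,2$. By \eqref{diss2}, the process $\rho_t=\|m_t^N\|_2^2$ has drift at most $-2\kappa\rho_t+2(K+d)$, and its quadratic variation is $8N^{-1}\rho_t\,\di t$. It\^o's formula for $\rho_t^p$, and the same computation for \eqref{MKV}, yield
\begin{equation}\label{moments}
\sup_{N,t}\|M(m_t^N)\|_{L^p}\le C,\qquad \|S_t\mu\|_2^2\le e^{-2\kappa t}\|\mu\|_2^2+\frac{K+d}{\kappa}.
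\end{equation}

\subsection{Proof of Theorem \ref{th:suff}}\label{sec:suff}

Steps 1 and 5 use only Assumption \ref{ass:b}.

\step{Step 1: Linearization.}
Given a continuous curve $(m_r)$ in $\Pc_2(\R^d)$, let $Q_{s,t}$ be the transition operator of the frozen diffusion
\begin{equation}\label{frozen}
\di\xi_r=b(\xi_r,m_r)\,\di r+\sqrt2\,\di W_r .
\end{equation}
There are $C,\omega>0$, independent of the curve, such that
\begin{equation}\label{Q}
\begin{aligned}
{}[Q_{s,t}\varphi]_1&\le Ce^{-\omega(t-s)}\min\big\{[\varphi]_1,\ (1+(t-s)^{-1/2})\|\varphi\|_\infty\big\},\\
[Q_{s,t}\varphi]_2&\le C\min\big\{[\varphi]_2,\ (1+(t-s)^{-1/2})[\varphi]_1\big\}.
\end{aligned}
\end{equation}
The first bound in terms of $[\varphi]_1$ is Eberle's contraction by reflection coupling \cite{Ebe16}, whose proof uses only \eqref{diss1} and the Lipschitz constant of the drift. For $t-s\le1$, the other bounds follow from differentiation of the stochastic flow and the Bismut--Elworthy--Li formula \cite{EL94}. For $t-s>1$, they follow by composition.

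Now let $m_r=\mu_r=S_r\mu$, and define
\[
\Kc_r^\mu\varphi(y)=\int\frac{\delta b}{\delta m}(x,\mu_r,y)\cdot D\varphi(x)\,\mu_r(\di x),\qquad\text{so that}\quad[\Kc_r^\mu\varphi]_2\le C\|D\varphi\|_{L^1(\mu_r)} .
\]
For Lipschitz $\varphi$, let $\varphi_r=\Gamma^\mu_{r,t}\varphi$ be the solution of the Volterra equation
\begin{equation}\label{volterra}
\varphi_r=Q_{r,t}\varphi+\int_r^tQ_{r,s}\Kc^\mu_s\varphi_s\,\di s .
\end{equation}
Equivalently, $-\partial_r\varphi_r=\Delta\varphi_r+b(\cdot,\mu_r)\cdot D\varphi_r+\Kc_r^\mu\varphi_r$ with $\varphi_t=\varphi$. By \eqref{Q} and Gronwall's lemma, uniformly in $\mu$,
\begin{equation}\label{short}
[\Gamma^\mu_{r,t}\varphi]_j\le Ce^{C(t-r)}[\varphi]_j\quad(j=1,2),\qquad[\Gamma^\mu_{r,t}\varphi]_2\le Ce^{C(t-r)}(t-r)^{-1/2}[\varphi]_1 .
\end{equation}

Let $\nu_r=S_r\nu$ be a second flow, and put $B_r=b(\cdot,\nu_r)-b(\cdot,\mu_r)$. Then
\[
\frac{\di}{\di r}\la\nu_r-\mu_r,\varphi_r\ra=\la\nu_r-\mu_r,B_r\cdot D\varphi_r\ra+\Big\la\mu_r,\Big(B_r-\int\frac{\delta b}{\delta m}(\cdot,\mu_r,y)(\nu_r-\mu_r)(\di y)\Big)\cdot D\varphi_r\Big\ra .
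\]
Both terms are bounded by $C\Wc_1(\mu_r,\nu_r)^2[\varphi_r]_2$. Using \eqref{short}, we get
\begin{equation}\label{taylor}
\big|\la S_t\nu-S_t\mu,\varphi\ra-\la\nu-\mu,\Gamma_{0,t}^\mu\varphi\ra\big|\le C_t\,[\varphi]_1\Wc_1(\mu,\nu)^2 .
\end{equation}
Hence the function $v(\tau,\mu)=\Phi(S_\tau\mu)$ satisfies
\begin{equation}\label{dv}
\partial_\mu v(\tau,\mu)=D\,\Gamma^\mu_{0,\tau}\Big[\frac{\delta\Phi}{\delta m}(S_\tau\mu,\cdot)\Big].
\end{equation}
Finally, subtracting the equations along the two flows gives
\begin{equation}\label{diff}
\Gamma^\mu_{s,t}\varphi-\Gamma^\nu_{s,t}\varphi=\int_s^t\Gamma^\nu_{s,r}f_r\,\di r,\qquad[f_r]_1\le C\Wc_1(\mu_r,\nu_r)\,[\Gamma^\mu_{r,t}\varphi]_2,
\end{equation}
where $f_r=-B_r\cdot D\varphi_r+(\Kc^\mu_r-\Kc^\nu_r)\varphi_r$.

If $\mu_*$ is stationary, $\Gamma_t^*:=\Gamma^{\mu_*}_{0,t}$ is a semigroup, and \eqref{Q} and \eqref{volterra} imply
\begin{equation}\label{upgrade}
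[\Gamma_t^*\varphi]_1\le Ce^{-\omega t}[\varphi]_1+C\int_0^te^{-\omega(t-s)}\|D\Gamma_s^*\varphi\|_{L^2(\mu_*)}\,\di s .
\end{equation}

\step{Step 2: Decay of the derivatives of $v$.}
Let $\zeta$ be a bounded vector field. Apply \eqref{taylor} with $\mu=\mu_*$ and with $\nu$ the image of $\mu_*$ under $x\mapsto x+\varepsilon\zeta(x)$. Dividing by $\varepsilon\to0$ and using Assumption \ref{ass:S}, we find
\[
|\la\mu_*,\zeta\cdot D\Gamma_t^*\varphi\ra|\le C_0e^{-\lambda t}[\varphi]_1\|\zeta\|_{L^2(\mu_*)} .
\]
Thus $\|D\Gamma_t^*\varphi\|_{L^2(\mu_*)}\le C_0e^{-\lambda t}[\varphi]_1$. By \eqref{upgrade}, $[\Gamma_t^*\varphi]_1\le Ce^{-\lambda't}[\varphi]_1$ for some $\lambda'>0$.

Suppose that $\Wc_1(\mu_s,\mu_*)\le\eta$ on $[r,r+1+T_1]$. We use \eqref{diff} with $\nu=\mu_*$ on $[r+1,r+1+T_1]$, and the smoothing bound in \eqref{short} on $[r,r+1]$. This gives
\[
[\Gamma^\mu_{r,r+1+T_1}\varphi]_2\le\big(Ce^{-\lambda'T_1}+C_{T_1}\eta\big)[\varphi]_2\le\tfrac12[\varphi]_2,
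\]
once $T_1$ is fixed large and then $\eta$ small. By Assumption \ref{ass:S}, we have $\Wc_1(\mu_s,\mu_*)\le\eta$ for all $s\ge t_1:=C+\lambda^{-1}\log M(\mu)$. Before time $t_1$ we use \eqref{short}, which costs a factor $e^{Ct_1}$, that is, a power of $M(\mu)$. So there are $q,\gamma>0$ such that
\begin{equation}\label{decay}
[\Gamma^\mu_{r,t}\varphi]_j\le CM(\mu)^qe^{-\gamma(t-r)}[\varphi]_j,\qquad 0\le r\le t,\quad j=1,2 .
\end{equation}
The case $j=1$ follows from the case $j=2$ and \eqref{short}. By \eqref{taylor}, $\Gamma^\mu_{0,t}\varphi$ is the linear derivative of $\mu\mapsto\la S_t\mu,\varphi\ra$. Integrating it along the segment from $\mu$ to $\nu$ gives
\begin{equation}\label{contraction}
\Wc_1(S_t\mu,S_t\nu)\le C(M(\mu)+M(\nu))^qe^{-\gamma t}\Wc_1(\mu,\nu).
\end{equation}

From now on, $\Phi$ is a component of $b(x,\cdot)$ or of $D_xb(x,\cdot)$ for some fixed $x\in\R^d$. These functions are of class $\Cc^2$, with bounds independent of $x$. In particular
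\[
\Big[\frac{\delta\Phi}{\delta m}(\mu,\cdot)\Big]_2\le C,\qquad\Big[\frac{\delta\Phi}{\delta m}(\mu,\cdot)-\frac{\delta\Phi}{\delta m}(\nu,\cdot)\Big]_1\le C\Wc_1(\mu,\nu).
\]
We insert \eqref{decay} and \eqref{contraction} into \eqref{dv} and \eqref{diff}, and use $\int_0^\tau e^{-2\gamma r}e^{-\gamma(\tau-r)}\di r\le Ce^{-\gamma\tau}$. After increasing $q$, we obtain
\begin{equation}\label{vbounds}
\begin{aligned}
|\partial_\mu v(\tau,\mu)(y)|&\le CM(\mu)^qe^{-\gamma\tau},\\
|\partial_\mu v(\tau,\mu)(y)-\partial_\mu v(\tau,\nu)(y)|&\le C(M(\mu)+M(\nu))^qe^{-\gamma\tau}\Wc_1(\mu,\nu).
\end{aligned}
\end{equation}
Moving one atom of an empirical measure $\mu$ in the second bound shows that $|\partial^2_\mu v(\tau,\mu)(y,y')|\le CM(\mu)^qe^{-\gamma\tau}$ at every atom $y'$ of $\mu$. With \eqref{moments}, this proves
\begin{equation}\label{RZ}
\|R_s\|_{L^p}+\|Z_s^i\|_{L^p}\le\frac CN\,e^{-\gamma(t-s)} .
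\end{equation}

\step{Step 3: Fluctuations.}
We first treat $Y_0=v(t,m_0^N)$. Let
\[
\theta_j=\frac1N\sum_{i\le j}\delta_{X_0^i}+\Big(1-\frac jN\Big)\mu_0,
\]
so that $\theta_0=\mu_0$ and $\theta_N=m_0^N$. Write
\[
v(t,\theta_j)-v(t,\theta_{j-1})=A_j+A_j',\qquad A_j=\frac1N\Big\la\delta_{X_0^j}-\mu_0,\frac{\delta v}{\delta m}(t,\theta_{j-1},\cdot)\Big\ra .
\]
Since $\Wc_1(\theta_j,\theta_{j-1})\le(|X_0^j|+\|\mu_0\|_2)/N$, the bounds \eqref{vbounds} give
\[
\|A_j\|_{L^p}\le Ce^{-\gamma t}/N,\qquad\|A_j'\|_{L^p}\le Ce^{-\gamma t}/N^2 .
\]
The $A_j$ are martingale differences for the filtration $\sigma(X_0^1,\dots,X_0^j)$. Hence $\E[\sum_{j\le N}A_j|\Gc_0]=\sum_{j\le k}A_j$, and Burkholder's inequality yields
\begin{equation}\label{initial}
\|\widehat Y_0-\Phi(\mu_t)\|_{L^p}\le Ce^{-\gamma t}\frac{\sqrt k}N .
\end{equation}
For $k=N$ this is a bound on $Y_0$ itself. We combine it with \eqref{ito}, \eqref{RZ} and the Burkholder--Davis--Gundy inequality to get
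\begin{equation}\label{fluct}
\|Y_s-\Phi(\mu_t)\|_{L^p}\le\frac C{\sqrt N}\,e^{-\gamma(t-s)},\qquad0\le s\le t .
\end{equation}

We shall need to replace the fixed point $x$ by the position of a particle. Let $\psi$ be a random $C^1$ field on $\R^d$ and $a>0$. We claim that
\begin{equation}\label{morrey}
\sup_x\big(\|\psi(x)\|_{L^{p'}}+\|D\psi(x)\|_{L^{p'}}\big)\le C_{p'}a\ \text{ for all }p'\quad\Longrightarrow\quad\|\psi(X_t^i)\|_{L^p}\le Ca .
\end{equation}
Indeed, for $p'>d$, Morrey's inequality on the unit ball around $x$ gives
\[
|\psi(x)|^{p'}\le C(1+|x|)^{d+1}\Lambda^{p'},\qquad\Lambda^{p'}=\int\frac{|\psi(z)|^{p'}+|D\psi(z)|^{p'}}{(1+|z|)^{d+1}}\,\di z,
\]
and $\|\Lambda\|_{L^{p'}}\le Ca$. Take $p'>\max(p,d)$ so large that $(d+1)p/(p'-p)\le2$. Then \eqref{morrey} follows from H\"older's inequality, since $\E|X_t^i|^2=\E\|m_t^N\|_2^2\le C$.

By \eqref{fluct} at $s=t$, the field $\psi=b(\cdot,m_t^N)-b(\cdot,\mu_t)$ satisfies the hypothesis of \eqref{morrey} with $a=N^{-1/2}$. Therefore
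\begin{equation}\label{beta}
\|\beta_t^i-b(X_t^i,\mu_t)\|_{L^p}\le\frac C{\sqrt N},\qquad t\ge0 .
\end{equation}

\step{Step 4: Filtering.}
For $i\le k$, the variable $b(X_s^i,\mu_s)$ is $\Gc_s$-measurable, and $\Phi(\mu_t)$ is deterministic. Subtracting them does not change the conditional covariance in \eqref{FKK}. By \eqref{fluct} and \eqref{beta},
\[
\big\|\mathrm{Cov}(Y_s,\beta_s^i\,|\,\Gc_s)\big\|_{L^p}\le2\,\|Y_s-\Phi(\mu_t)\|_{L^{2p}}\|\beta_s^i-b(X_s^i,\mu_s)\|_{L^{2p}}\le\frac CN\,e^{-\gamma(t-s)} .
\]
Together with \eqref{RZ}, this shows that all the integrands in \eqref{FKK} are bounded in $L^p$ by $Ce^{-\gamma(t-s)}/N$. There are $k$ stochastic integrals, driven by independent Brownian motions. So \eqref{initial} and the Burkholder--Davis--Gundy inequality give
\[
\big\|\E[\Phi(m_t^N)\,|\,\Gc_t]-\Phi(\mu_t)\big\|_{L^p}\le C\,\frac{\sqrt k}N .
\]
Let $\Pi_t$ be a regular conditional law of $m_t^N$ given $\Gc_t$, and set
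\[
\psi(x)=\int\big(b(x,m)-b(x,\mu_t)\big)\Pi_t(\di m).
\]
We have just verified the hypothesis of \eqref{morrey} for this field, with $a=\sqrt k/N$. Since $u_t^i=\psi(X_t^i)$, we conclude that
\begin{equation}\label{key}
\sup_{t\ge0}\E|u_t|^2=\sup_{t\ge0}\sum_{i=1}^k\E|u_t^i|^2\le C\,\frac{k^2}{N^2}.
\end{equation}

\step{Step 5: Hypercontractivity of the frozen diffusion.}
Let $\nu_s$ be the law at time $s$ of \eqref{frozen} started from an arbitrary point. When the curve $(m_r)$ is constant, we also allow $\nu_s$ to be the invariant law. We show that there is $T_0$, depending only on $d$ and $b$, such that
\begin{equation}\label{hyper}
\|Q_{s,s+T_0}f\|_{L^4(\nu_s)}\le\|f\|_{L^2(\nu_{s+T_0})},\qquad s\ge0 .
\end{equation}
The argument follows the strategy of F.-Y.~Wang \cite{Wan97,Wan17}.

Let $\delta=\kappa/8$, and let $\xi,\xi'$ be independent solutions started from the same point. It\^o's formula for $e^{\delta|\xi-\xi'|^2}$ and \eqref{diss1} give
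\begin{equation}\label{gauss}
\iint e^{\delta|x-y|^2}\nu_s(\di x)\nu_s(\di y)\le C .
\end{equation}
By \eqref{Q} and Fatou's lemma, this bound passes to the invariant law.

Let $t=s+\tau$ with $\tau\ge1$. If $\xi$ starts from $x$ at time $t-1$, the process $\xi_r+(t-r)(y-x)$ starts from $y$ and ends at $\xi_t$. It solves \eqref{frozen} up to an extra drift bounded by $C|x-y|$. Girsanov's theorem and H\"older's inequality give the Harnack inequality
\[
(Q_{t-1,t}f(x))^{4/3}\le e^{C|x-y|^2}\,Q_{t-1,t}f^{4/3}(y),\qquad f\ge0 .
\]
By \eqref{diss1}, two solutions started from $x$ and $y$ at time $s$ and driven by the same noise are, at time $t-1$, at squared distance at most $e^{-2\kappa(\tau-1)}|x-y|^2+K/\kappa$. Hence, with $\varepsilon=Ce^{-2\kappa\tau}$,
\[
(Q_{s,t}f(x))^{4/3}\le Ce^{\varepsilon|x-y|^2}\,Q_{s,t}f^{4/3}(y).
\]
Divide by the exponential, integrate in $y$ against $\nu_s$, and apply Jensen's inequality. By duality, $Q_{s,t}(x,\cdot)$ has a density $g_x$ with respect to $\nu_t$, and
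\[
\|g_x\|_{L^4(\nu_t)}\le C\Big(\int e^{\varepsilon|x-y|^2}\nu_s(\di y)\Big)^{3/4}.
\]
On the other hand, \eqref{Q} gives $\|g_x-1\|_{L^1(\nu_t)}\le Ce^{-\omega\tau}\int|x-y|\,\nu_s(\di y)$. We interpolate with $\|\cdot\|_{L^2}\le\|\cdot\|_{L^1}^{1/3}\|\cdot\|_{L^4}^{2/3}$ and use \eqref{gauss}. As soon as $4\varepsilon\le\delta$, this yields
\[
\int\|g_x-1\|^4_{L^2(\nu_t)}\,\nu_s(\di x)\le Ce^{-4\omega\tau/3}.
\]
Fix $\tau=T_0$ so large that the right-hand side is at most $1/16$. Then $\|Q_{s,t}h\|_{L^4(\nu_s)}\le\frac12\|h\|_{L^2(\nu_t)}$ whenever $\la\nu_t,h\ra=0$. Write $f=c+h$ with such an $h$, and put $a=\|h\|_{L^2(\nu_t)}$. Since $\la\nu_s,Q_{s,t}h\ra=0$,
\[
\|Q_{s,t}f\|_{L^4(\nu_s)}^4\le c^4+\tfrac32c^2a^2+\tfrac12|c|a^3+\tfrac1{16}a^4\le(c^2+a^2)^2 .
\]
This is \eqref{hyper}. By Minkowski's inequality, \eqref{hyper} extends to products of such diffusions, with possibly different starting points.

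\step{Step 6: Estimation of $\mathcal E_N^k$.}
Take $m_r=\mu_r$, and condition on $X_0^{[k]}=(x_1,\dots,x_k)$. Let $\alpha_s$ be the conditional law of $X_s^{[k]}$, and set $\bar\nu_s=\bigotimes_{i\le k}Q_{0,s}(x_i,\cdot)$. Let $t=s+T_0$ and $\bar Q=Q_{s,t}^{\otimes k}$. For bounded $f$, the entropy inequality $\la\alpha,f\ra\le H(\alpha|\nu)+\log\la\nu,e^f\ra$, applied to $f/2$, and \eqref{girsanov} give
\[
\la\alpha_t,f\ra\le\big\la\alpha_s,2\log\bar Qe^{f/2}\big\ra+\frac12\,\E\Big[\int_s^t|u_r|^2\di r\,\Big|\,\Gc_0\Big].
\]
A second use of the entropy inequality, followed by \eqref{hyper}, gives
\[
\big\la\alpha_s,2\log\bar Qe^{f/2}\big\ra\le\frac12H(\alpha_s|\bar\nu_s)+\frac12\log\big\la\bar\nu_s,(\bar Qe^{f/2})^4\big\ra\le\frac12H(\alpha_s|\bar\nu_s)+\log\la\bar\nu_t,e^f\ra .
\]
We take the supremum over $f$ and average over the initial positions. By \eqref{key}, the function $e(s)=\E H(\alpha_s|\bar\nu_s)$ satisfies
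\[
e(s+T_0)\le\tfrac12e(s)+Ck^2/N^2 .
\]
For $s\le T_0$, \eqref{girsanov} and \eqref{key} give $e(s)\le Ck^2/N^2$. This bound therefore holds for all $s$. Since $\E\alpha_s=\pi_s^{k,N}$ and $\E\bar\nu_s=\mu_s^{\otimes k}$, the convexity of $H$ proves \eqref{sharp}. Finally, by the chain rule for entropy, convexity and \eqref{girsanov},
\[
\mathcal E_N^k(t,T)\le H\big(\pi_t^{k,N}\big|\mu_t^{\otimes k}\big)+\frac14\int_t^{t+T}\E|u_r|^2\di r\le C(1+T)\frac{k^2}{N^2}.
\]
This completes the proof.\qed

\subsection{Proof of Theorem \ref{th:nec}}

\step{Step 1: Attraction.}
For fixed $N$, \eqref{particles} is a nondegenerate diffusion with Lipschitz drift, and $\sum_i|x_i|^2$ is a Lyapunov function by \eqref{diss2}. Hence $\pi_t^{1,N}$ converges in total variation, as $t\to\infty$, to a law $\pi^{1,N}_\infty$ that does not depend on $\mu_0$ \cite{MT93}. The hypothesis for $k=1$ and Pinsker's inequality give
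\[
\limsup_{t\to\infty}\|S_t\mu_0-\pi_\infty^{1,N}\|_{TV}\le C_{\mu_0}/N .
\]
So $(\pi_\infty^{1,N})_N$ is a Cauchy sequence. Its limit $\mu_*$ satisfies $S_t\mu_0\to\mu_*$ for every $\mu_0$ with moments of all orders. By \eqref{moments}, the convergence holds in $\Wc_1$, and $\|\mu_*\|_2^2\le(K+d)/\kappa$. By continuity of the flow, $\mu_*$ is stationary. It is thus the invariant law of \eqref{frozen} with $m_r=\mu_*$, and it satisfies \eqref{gauss}.

\step{Step 2: Linear stability.}
Take $\mu_0=\mu_*$. Let $\mathcal D$ be the set of $C^2$ functions whose first and second derivatives are bounded and Lipschitz. Since $b\in\Cc^3$, \eqref{volterra} shows that $\Gamma_t^*$ preserves $\mathcal D$. Let $\varphi\in\mathcal D$ with $[\varphi]_1\le1$. By \eqref{gauss}, under $\mu_*^{\otimes N}$ the variable $N^{-1/2}\sum_i(\varphi(x_i)-\la\mu_*,\varphi\ra)$ is sub-Gaussian, uniformly in $N$ and $\varphi$. The hypothesis for $k=N$ and the entropy inequality therefore give
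\[
N\,\E\la m_t^N-\mu_*,\varphi\ra^2\le C\qquad\text{for all }t\text{ and }N .
\]
Apply \eqref{ito} with $\Phi(\mu)=\la\mu,\varphi\ra$. For fixed $t$ and $\varphi$, the drift term is $O(1/N)$, and the martingale is orthogonal to $Y_0-\Phi(\mu_*)$. Hence
\[
\limsup_{N\to\infty}\int_0^t\E\big\la m_s^N,|\partial_\mu v(t-s,m_s^N)|^2\big\ra\,\di s\le C,
\]
with $C$ independent of $t$ and $\varphi$. For fixed $s$, $m_s^N\to\mu_*$ in probability, by the classical propagation of chaos. So \eqref{dv} yields $\int_0^\infty\|D\Gamma_s^*\varphi\|^2_{L^2(\mu_*)}\di s\le C$. By \eqref{upgrade} and Young's convolution inequality,
\[
\int_0^\infty[\Gamma_s^*\varphi]_1^2\,\di s\le C[\varphi]_1^2,\qquad\varphi\in\mathcal D .
\]
We conclude by Datko's argument \cite{Dat70}. By \eqref{short}, $[\Gamma_t^*\varphi]_1^2\le C\int_{t-1}^t[\Gamma_s^*\varphi]_1^2\di s$ for $t\ge1$, so the semigroup is bounded on $\mathcal D$. It follows that
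\[
t\,[\Gamma_t^*\varphi]_1^2\le C\int_0^t[\Gamma_s^*\varphi]_1^2\,\di s\le C[\varphi]_1^2 .
\]
Choose $T$ such that $[\Gamma_T^*\varphi]_1\le\frac14[\varphi]_1$ on $\mathcal D$. The functions in $\mathcal D$ suffice to compute $\Wc_1$ by duality. So \eqref{taylor} provides $\eta>0$ such that
\begin{equation}\label{local}
\Wc_1(\mu,\mu_*)\le\eta\quad\Longrightarrow\quad\Wc_1(S_T\mu,\mu_*)\le\tfrac12\Wc_1(\mu,\mu_*).
\end{equation}

\step{Step 3: Global rate.}
Let $\mathcal B=\{\mu:\|\mu\|_2\le r_0\}$ with $r_0^2=4(K+d)/\kappa$. This set is invariant under the flow, by \eqref{diss2}. We claim that, for some $n$, $\Wc_1(S_{2nT}\mu,\mu_*)\le\eta$ for all $\mu\in\mathcal B$.

Otherwise, by \eqref{local}, there are $\mu^n\in\mathcal B$ with $\Wc_1(S_{jT}\mu^n,\mu_*)>\eta$ for all $j\le2n$. Let $Q^n$ be the frozen transition operator along the flow of $\mu^n$. By \eqref{Q}, $S_{nT}\mu^n$ is within $\Wc_1$-distance $Ce^{-\omega nT}$ of $Q^n_{0,nT}(0,\cdot)$. Each moment of the latter measure is bounded uniformly in $n$, by \eqref{diss1} and because $b(0,\cdot)$ is bounded on $\mathcal B$. A subsequence of $S_{nT}\mu^n$ therefore converges in $\Wc_1$ to a measure $\nu$ with moments of all orders. It satisfies $\Wc_1(S_{jT}\nu,\mu_*)\ge\eta$ for every $j$, which contradicts Step 1.

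The claim and \eqref{local} give $\lambda\in(0,\kappa]$ such that
\[
\Wc_1(S_t\mu,\mu_*)\le Ce^{-\lambda t}\Wc_1(\mu,\mu_*),\qquad\mu\in\mathcal B .
\]
If $\mu\notin\mathcal B$, then \eqref{moments} gives $\Wc_1(S_t\mu,\mu_*)\le Ce^{-\kappa t}\|\mu\|_2$ until the flow enters $\mathcal B$. From that time on, the previous bound applies. Since $\|\mu\|_2\le2\Wc_2(\mu,\mu_*)$ outside $\mathcal B$, Assumption \ref{ass:S} follows.\qed

\subsection{Proof of Corollary \ref{cor}}

\step{Case (i).}
Taking $\xi'=0$ gives \eqref{diss2}. Next, let $(\xi,\xi')=(x,y)$ on an event of probability $\varepsilon$, and let $\xi=\xi'$ have conditional law $\mu$ on its complement. Dividing by $\varepsilon\to0$ gives \eqref{diss1} with $\kappa=\lambda$. Synchronous coupling gives $\Wc_2(S_t\mu,S_t\nu)\le e^{-\lambda t}\Wc_2(\mu,\nu)$. The flow therefore has a fixed point, and Assumption \ref{ass:S} holds.

\step{Case (ii).}
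Let $U_m=\frac{\delta\Psi}{\delta m}(m,\cdot)$. The probability measure $\tilde m\propto e^{-U_m}$ is the reversible law of \eqref{frozen} with $m_r=m$. By \eqref{hyper} and Gross's theorem \cite[Section 5.2]{BGL14}, it satisfies a log-Sobolev inequality with a constant independent of $m$.

Let $\Fc(\mu)=\Psi(\mu)+\int\mu\log\mu$. By convexity, $\Psi$ is the supremum of its tangent affine maps. So $\Fc$ is a supremum of functions of the form $H(\cdot|\tilde m)+c_m$, and it has a minimizer $\mu_*$. The first-order condition reads $\mu_*=\tilde\mu_*$. Consequently,
\[
\Fc(\mu)-\Fc(\mu_*)-H(\mu|\mu_*)=\Psi(\mu)-\Psi(\mu_*)-\la\mu-\mu_*,U_{\mu_*}\ra\in\big[0,\,C\Wc_1(\mu,\mu_*)^2\big].
\]
We now use the theorem of Chizat \cite{Chi22}, obtained independently in \cite{NWS22}. It applies when the drift is Lipschitz, $\Psi$ is flat convex, $\Fc$ has a minimizer, and the measures $\tilde m$ satisfy a uniform log-Sobolev inequality. It gives $c>0$ such that
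\[
\Fc(S_t\mu)-\Fc(\mu_*)\le e^{-ct}\big(\Fc(\mu)-\Fc(\mu_*)\big)\qquad\text{whenever }\Fc(\mu)<\infty .
\]

Let $X$ solve \eqref{MKV} with initial law $\mu$, and let $\xi_*\sim\mu_*$ be optimally coupled with $X_0$ and independent of the noise. On $[0,1]$, the process $X_s+(1-s)(\xi_*-X_0)$ starts with law $\mu_*$ and ends at $X_1$. It solves \eqref{frozen} with $m_r=\mu_*$, up to a drift whose $L^2$ norm is at most $C\Wc_2(\mu,\mu_*)$. By Girsanov's theorem, $H(S_1\mu|\mu_*)\le C\Wc_2(\mu,\mu_*)^2$.

The log-Sobolev inequality for $\mu_*$ implies Talagrand's inequality \cite[Section 9.6]{BGL14}. For $t\ge1$ we thus obtain
\[
\Wc_2(S_t\mu,\mu_*)^2\le CH(S_t\mu|\mu_*)\le Ce^{-c(t-1)}\big(\Fc(S_1\mu)-\Fc(\mu_*)\big)\le Ce^{-ct}\,\Wc_2(\mu,\mu_*)^2 .
\]
For $t\le1$ the same bound follows from the Lipschitz continuity of the flow. Hence Assumption \ref{ass:S} holds, and Theorem \ref{th:suff} applies.\qed

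\end{document}
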